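\documentclass{amsart}
\usepackage{amssymb,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{{\bm k}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\co}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\ch}{\operatorname{ch}}
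\newcommand{\CH}{\operatorname{CH}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Arithmetic volumes in arbitrary signature]{Arithmetic volumes of unitary Shimura varieties of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an imaginary quadratic field of odd discriminant. For every signature $(r,s)$ we compute the arithmetic volume of the metrized Hodge bundle on the $\mathrm{GU}(r,s)$ Shimura variety of principally polarized abelian varieties. The formula is an equality of real numbers, with an explicit contribution from each ramified prime. The case $s=1$ is a theorem of Bruinier and Howard. We also compute the arithmetic volume of a natural integral structure on the canonical bundle, for polarizations of any degree.
\end{abstract}

\maketitle

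\section{Introduction}

The arithmetic volume of a Shimura variety is the top self-intersection of a metrized automorphic line bundle on an integral model. For the modular curve, Bost and K\"uhn \cite{Ku} expressed it in terms of $\zeta'(-1)/\zeta(-1)$. Similar formulas followed for Shimura curves \cite{KRY}, for Hilbert modular surfaces \cite{BBK} and, up to logarithms of bad primes, for orthogonal Shimura varieties \cite{Ho}. Bruinier and Howard \cite{BH} found an exact formula for $\mathrm{GU}(n-1,1)$, and Guo \cite{Guo} has treated the same signature over CM fields. These proofs rest on special divisors. In signature $(r,s)$ with $r,s\ge2$, the Kudla--Rapoport cycles have higher codimension.

Two other lines of work suggest the shape of the general answer. Maillot and R\"ossler \cite{MR} conjectured a formula for the arithmetic Chern characters of eigenbundles in de Rham cohomology. They proved a form of it for abelian schemes and Dirichlet characters, after inverting the ramified primes; see also K\"ohler's proportionality principle \cite{Ko}. Over function fields, Feng, Yun and Zhang \cite{FYZ} expressed arithmetic volumes of moduli of shtukas through derivatives of $L$-functions, weighted by \emph{eigenweights} that are computed in \cite{Fe,WW}.

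Here we prove an exact formula for $\mathrm{GU}(r,s)$, taking account of both the boundary and the ramified primes.

\subsection{The volume formulas}

Let $\kk\subset\C$ be imaginary quadratic, with odd discriminant $-D$ and quadratic character $\eps$. Put
\[
C=-\frac{L'(0,\eps)}{L(0,\eps)}-\frac{\log D}{2},\qquad
\mathbf b_k=-2\,\frac{L'(1-k,\eps^k)}{L(1-k,\eps^k)}-\sum_{j=1}^{k-1}\frac1j ,
\]
where $L(\cdot,\eps^k)=\zeta$ for even $k$. Fix $r\ge s\ge1$, and set $n=r+s$ and $d=rs$. The case $r<s$ reduces to this one by conjugating the $\co_\kk$-action. For $2\le k\le n$ define
\begin{equation}\label{eq:w}
w_k=\frac{1}{\chi^{(r^s)}(1^d)}\sum_{j=0}^{\min(k,s)-1}(-1)^j\,\chi^{(r^s)+(k-j,1^j)}(k-1,1^{d+1}).
\end{equation}
Here $\chi^\mu(\nu)$ is the value on the cycle type $\nu$ of the irreducible character $\chi^\mu$ of a symmetric group, and partitions are added entrywise. Up to a common factor, these are the eigenweights of \cite{FYZ,Fe}.

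Let $W$ be a hermitian space of signature $(r,s)$ containing a self-dual lattice. Let $\mathcal M_W$ be the moduli stack of principally polarized abelian varieties with $\co_\kk$-action of signature $(r,s)$ whose rational homology is $W$, up to positive scaling. Its Hodge bundle $\widehat\omega^{\mathrm{Hdg}}$ is the bundle of invariant $n$-forms, with metric $\|a\|^2=|(2\pi)^{-n}\int a\wedge\bar a|$. The arithmetic volume does not depend on the choice of integral model (\S\ref{ss:models}). For even $n$ and $p\mid D$ put
\[
y_p=\Big(\frac{-1}{p}\Big)^{n/2}\inv_p(W)\,p^{-n/2},\qquad \inv_p(W)=(\det W,-D)_p .
\]

\begin{bigtheorem}\label{thm:A}
On $\mathcal M_W$, and on each of its geometric components,
\begin{align*}
\frac{\widehat{\vol}(\widehat\omega^{\mathrm{Hdg}})}{\vol_\C(\widehat\omega^{\mathrm{Hdg}})}
={}&\frac{(d+1)(r-s)^2}{n}\,C+2\sum_{k=2}^n w_k\mathbf b_k-2\sum_{\substack{3\le k\le n\\ k\text{ odd}}}w_k\log D\\
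&+\begin{cases}\displaystyle \frac{s(d+1)}{n}\sum_{p\mid D}\frac{1-y_p}{1+y_p}\log p&\text{if $n$ is even,}\\ 0&\text{if $n$ is odd.}\end{cases}
\end{align*}
\end{bigtheorem}

If $s=1$ then every $w_k$ is $1$, and this is the arithmetic volume formula of \cite[Theorem A]{BH}. In signature $(2,2)$ we have $(w_2,w_3,w_4)=(2,1,2)$, and the right hand side is
\[
4\mathbf b_2+2\mathbf b_3+4\mathbf b_4-2\log D+\frac52\sum_{p\mid D}\frac{p^2-\inv_p(W)}{p^2+\inv_p(W)}\log p .
\]

The second formula allows any integral hermitian lattice $L$ of signature $(r,s)$. Let $X_L$ be the associated connected Shimura variety, and let $0\to E\to\cV\to Q\to0$ be the Hodge filtration of an $\co_\kk$-eigenbundle in de Rham cohomology. With the integral structures of \S\ref{s:families}, put $\widehat{\mathcal K}=\det\operatorname{Hom}(Q,E)$. On $X_L$ this is the canonical bundle.

\begin{bigtheorem}\label{thm:B}
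For every $L$ we have
\[
\widehat{\vol}(\widehat{\mathcal K})=\Big(n\sum_{k=2}^n w_k\mathbf b_k\Big)\vol_\C(\widehat{\mathcal K}).
\]
\end{bigtheorem}

\begin{remark}
We do not remove the hypothesis of \cite{BH} that $D$ is odd. For even $D$ our proof gives Theorem \ref{thm:B} with the $\mathbf b_k$ replaced by constants depending only on $k$ and $\kk$, which we do not evaluate.
\end{remark}

\subsection{Outline of the paper}

Section \ref{s:families} sets up integral models. In \S\ref{s:vanishing} we show that the Chern classes of $\cV$ vanish on every fiber of a compactified model. For the full de Rham bundle such vanishing is due to Esnault and Viehweg \cite{EV}. Applying a fixed point formula to a root of unity is the idea of \cite{MR}, and the Frobenius argument in characteristic $p$ is well known.

In \S\S\ref{s:hecke}--\ref{s:heights} we use Hecke equidistribution to prove that $\widehat{\ch}_k(\cV)$ is numerically a constant multiple of $\ch_{k-1}(E)$. For $k\ge2$ the constant is independent of the signature and the lattice. The model is Gross's proof \cite{Gr} of the Chowla--Selberg formula, which concerns $k=1$. Hecke operators were applied to Chern classes of flat automorphic bundles by Esnault and Harris \cite{EH}. The use of the linear independence of logarithms of primes is borrowed from \cite{BH}.

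Section \ref{s:ramified} computes the contribution of the ramified primes to the volume of the Hodge bundle. In \S\ref{s:volumes} we assemble the formulas, and evaluate the constants by comparing the case $s=1$ with \cite{BH}. That theorem is thus an input to ours.

\subsection{Notation and conventions}

We fix $\kk\subset\bar\Q\subset\C$. Chow groups have rational coefficients, and $p_k=k!\ch_k$ is the $k$-th power sum of Chern roots. The parity of $D$ is used only in Lemma \ref{lem:product} and in \S\S\ref{s:ramified}--\ref{s:volumes}. The inequality $r\ge s$ is used only in those two sections.

\section{Families and their integral models}\label{s:families}

\subsection{Families}

A \emph{family} is a polarized abelian scheme $A$ with $\co_\kk$-action over a smooth connected quasi-projective $\bar\Q$-variety $X$, such that the Rosati involution induces conjugation on $\co_\kk$. We assume that $A[12]$ and $A^\vee[12]$ are constant, as can be arranged by a finite \'etale cover.

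Let $\omega\subset\cH=H^1_{\mathrm{dR}}(A/X)$ be the Hodge filtration. Write $\cH=\cV\oplus\cV^c$, where $\co_\kk$ acts on $\cV^c$ through the structure map and on $\cV$ through its conjugate. Put
\[
E=\omega\cap\cV,\quad E^c=\omega\cap\cV^c,\quad Q=\cV/E,\quad \xi=c_1(E),\quad\lambda=c_1(\omega).
\]
The signature $(r,s)$ consists of the ranks of $E^c$ and $E$. The polarization gives an alternating pairing on $\cH$, equal to $\frac1{2\pi i}\int a\wedge b$ for an elliptic curve. We metrize $H^{1,0}$ and $H^{0,1}$ by $\|a\|^2=|\langle a,\bar a\rangle|$. Then $E^c\cong Q^\vee$ isometrically. The curvatures of $E$ and $Q$ are $-\theta^*\wedge\theta$ and $-\theta\wedge\theta^*$, where $\theta$ is the Higgs field. Hence
\begin{equation}\label{eq:flat}
p_k(E)+p_k(Q)=0\quad\text{as differential forms, for }k\ge1 .
\end{equation}

For an integral hermitian lattice $L\subset W$, let $\Gamma_L\subset\mathrm U(L)$ be the subgroup acting trivially on $L/12L$ and $L^\vee/12L^\vee$. It is neat and lies in $\SU(W)$. The quotient $X_L$ of the symmetric domain by $\Gamma_L$ carries a family, and every family is pulled back from some $X_L$.

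\begin{lemma}\label{lem:product}
If $L$ is self-dual and $r,s\ge1$, some point of $X_L$ is a product of CM elliptic curves, with the product action and polarization.
\end{lemma}

\begin{proof}
Let $L_1$ be $\det L$ with its form multiplied by $(-1)^s$, and put $L'=L_1\oplus\langle1\rangle^{r-1}\oplus\langle-1\rangle^s$. There is an isometry $L'_\Q\cong W$ carrying $\det L'$ to $\det L$. By Jacobowitz's theorem (see \cite[\S4.1]{BH}) the two lattices are locally isometric. The local isometries can be given determinant $1$, because $L'$ has a summand of rank one. Strong approximation for $\SU(W)$ gives $L\cong L'$, and this splitting provides the point.
\end{proof}

\subsection{Models}\label{ss:models}

A \emph{model} of a family is a normal proper flat scheme $\cS$ over the integers of a number field $F\supset\kk$ with the following properties.
\begin{enumerate}
\item $S=\cS_{\bar\Q}$ is a smooth projective compactification of $X$ with normal crossing boundary.
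\item $A$ and $A^\vee$ extend to semi-abelian schemes $G$ and $G'$ over $\cS$, and $E,E^c$ extend to subbundles of $\omega=\omega_G$.
\item The metrics on $E$ and $E^c$ are log-singular in the sense of \cite{BKK}.
\end{enumerate}

Models exist. Zarhin's trick maps $X$ to a Siegel space of level $12$, by $(A\times A^\vee)^4$. The normalization in that space of a projective toroidal compactification over $\Z$ is a proper scheme carrying a semi-abelian scheme \cite[IV.6, V.5]{FC}. Starting from any projective compactification of $X$, blow up in the boundary to get an $S$ that maps to this scheme. Now normalize the closure of $S$ in the product of this scheme, a projective space and suitable Grassmann bundles. Property (2) follows because homomorphisms of semi-abelian schemes extend over a normal base. Property (3) follows from \cite[\S6]{BKK}, since over $S$ our bundles are orthogonal summands of the Siegel Hodge bundle. In the same way, a morphism $X'\to X$ extends to models after modifying the model of $X'$.

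By \cite{dJ} a model has a regular projective alteration, which is a model of a pulled-back family. There the arithmetic Chern classes of $E$, $E^c$, $Q$ and $\omega$ are defined by \cite{BKK}. We divide arithmetic degrees by the degree of the alteration and by $[F:\kk]$. By the projection formula the results are independent of all choices, and $\widehat\deg((0,c)\cdot\widehat\alpha)=c\int_S\alpha$. The volumes of a line bundle are $\widehat{\vol}=\widehat\deg(\widehat c_1^{\,\dim X+1})$ and $\vol_\C=\int_Sc_1^{\dim X}$.

Each geometric component of $\mathcal M_W$ has a finite \'etale cover $X_L$ with $L$ self-dual. We divide by the degree of the cover and sum over components. For $s=1$ this gives the volumes of \cite{BH}.

\subsection{The de Rham bundle}\label{ss:dR}

Over a normal base, restriction of $\mathbb G_m$-biextensions of semi-abelian schemes to the generic point is fully faithful, and the Poincar\'e biextension extends to a biextension $\mathcal P$ of $(G,G')$; see \cite[II.3, IV.7]{MB}. Following Mazur and Messing \cite{MM}, let $G'^\natural$ classify a point $y$ of $G'$ together with a splitting of the Lie algebra sequence of the extension $\mathcal P_y$ of $G$ by $\mathbb G_m$. Then $\cH=\Lie G'^\natural$ extends the de Rham bundle, and sits in an exact sequence
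\[
0\to\omega\to\cH\to\Lie G'\to0 .
\]
It is functorial in $(G,G',\mathcal P)$ and commutes with base change.

The pullback of $\mathcal P$ to $G^\natural\times G'^\natural$ has a tautological connection. Its curvature extends the de Rham pairing, and is perfect because it induces the obvious dualities on graded pieces. So a principal polarization makes $\cH$ symplectic, with $\omega$ Lagrangian.

At any point, $\mathcal P$ is pulled back from the Poincar\'e biextension of the abelian quotients $B$ and $B^\vee$ \cite[II.2]{FC}. The fiber of $\cH$ therefore has a functorial filtration with graded pieces
\begin{equation}\label{eq:pieces}
\Lie G'_{\mathrm{tor}},\qquad H^1_{\mathrm{dR}}(B),\qquad\omega_{G_{\mathrm{tor}}},
\end{equation}
where the subscript denotes the toric part. Each piece is free over $\co_\kk$ tensored with the residue field. Hence $\cH$ is locally free over $\co_\kk\otimes\co_\cS$, and its eigenspaces $\cV$ and $\cV^c$ are subbundles compatible with base change. We extend $Q$ to $\cS$ as $\cV/E$.

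\subsection{Eigenweights}

Regard the Chern classes of $E$ and $Q$ as indeterminates, and write $p_k=p_k(E)+p_k(Q)$. The quotient by $p_1,\dots,p_n$ is the cohomology ring of the Grassmannian $\Gr$ of $s$-planes in $n$-space. It vanishes in degree $d+1$, so there is a polynomial identity
\begin{equation}\label{eq:alpha}
\xi^{d+1}=\sum_{k=1}^np_k\,\alpha_k .
\end{equation}
For $\alpha$ of degree $d$ put $\{\alpha\}=\int_{\Gr}\alpha/\int_{\Gr}\xi^d$. By Mumford's proportionality theorem \cite{Mu}, this ratio can also be computed on a model of $X_L$.

\begin{lemma}\label{lem:weights}
We have $k\{p_{k-1}(E)\alpha_k\}=w_k$ for $k\ge2$. Moreover,
\[
\{\alpha_1\}=\frac{\chi^{(r+1,r^{s-1})}(1^{d+1})}{\chi^{(r^s)}(1^d)}=\frac{s(d+1)}n,\qquad\sum_{k=2}^nw_k=\frac{rs(d+1)}n .
\]
\end{lemma}

\begin{proof}
We argue as in \cite{Fe}. Up to the sign $(-1)^d$, push-forward along the universal Grassmann bundle sends the Schur class $s_\mu(E)$ to $s_{\mu-(r^s)}(E\oplus Q)$, or to $0$ if $\mu\not\supset(r^s)$. Multiply \eqref{eq:alpha} by $p_{k-1}(E)$, push forward, and take the coefficient of $p_k/k$. The left side is expanded using $p_\nu=\sum\chi^\mu(\nu)s_\mu$. The coefficient of $p_k/k$ in $s_\mu$ is $(-1)^j$ if $\mu=(k-j,1^j)$, and is $0$ otherwise. This gives \eqref{eq:w}.

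Pushing forward \eqref{eq:alpha} itself gives $\{\alpha_1\}$, which the hook length formula evaluates. Finally, apply to \eqref{eq:alpha} the sum of the derivatives in the Chern roots of $E$ and integrate over $\Gr$. This gives $s(d+1)=s\{\alpha_1\}+\sum w_k$.
\end{proof}

\section{Vanishing of Chern classes}\label{s:vanishing}

Fix a model $\cS$ of a family and an integer $k\ge1$.

\subsection{The special fibers}

Let $Y$ be proper over a finite field of characteristic $p\ne\ell$. Its geometric cohomology in degree $i$ has weights at most $i$ \cite{De}. By cohomological descent, the kernel of pullback to the normalization has weights less than $i$. With the Hochschild--Serre sequence this gives the following.

\begin{lemma}\label{lem:wt}
A class in $H^{2k}(Y,\Q_\ell(k))$ is zero if it vanishes on the normalization of $(Y_{\bar\F_p})_{\mathrm{red}}$. The group $H^{2k-1}(Y_{\bar\F_p},\Q_\ell(k))$ has no nonzero Frobenius invariants.
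\end{lemma}

\begin{proposition}\label{prop:special}
For every prime $v$ of $F$ not dividing $\ell$, we have $p_k(\cV)=0$ in $H^{2k}(\cS_v,\Q_\ell(k))$.
\end{proposition}

\begin{proof}
We may work on a normal variety $Z$ over $\bar\F_p$ mapping to $\cS_v$. The Frobenius of either of $G,G'$ is adjoint under $\mathcal P$ to the Verschiebung of the other. This holds at the generic point of $Z$, where it is a statement about $B$, and hence on $Z$ by full faithfulness. We obtain $\co_\kk$-linear maps
\begin{equation}\label{eq:FV}
\Phi:\cH^{(p)}\to\cH,\qquad\Psi:\cH\to\cH^{(p)}
\end{equation}
whose compositions are zero. The resulting periodic complex is exact on each piece in \eqref{eq:pieces}, so the kernels and images are subbundles.

It follows that $[\cH]=[\cH^{(p)}]=[\cH^{(p^2)}]$ in the Grothendieck group of bundles with $\co_\kk$-action. If $p\nmid D$, take eigenspaces. If $p\mid D$, use that $\cH$ is an extension of $\cV$ by itself. In both cases $(p^{2k}-1)p_k(\cV)=0$.
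\end{proof}

\subsection{The generic fiber}

\begin{proposition}\label{prop:generic}
We have $p_k(\cV)=0$ in $\CH^k(S)$.
\end{proposition}

\begin{proof}
We may work over $\C$. Let $m=12D$ and $\zeta=e^{2\pi i/m}$. Then $\kk\subset\Q(\zeta)$, and $1-\zeta$ is a unit. The semi-abelian scheme $\tilde G=\Z[\zeta]\otimes_{\co_\kk}G$ is quasi-projective over $S$. Choose a smooth projective compactification $f:P\to S$ of it to which the automorphism $[\zeta]$ extends.

We claim that the fixed locus in $P$ is the zero section. Let $x$ be fixed. Linearizing the action at $x$ gives a formal arc $\gamma$ through $x$, with generic point over $X$, such that $[\zeta]\gamma(t)=\gamma(\zeta t)$. The arc $f\circ\gamma$ depends only on $t^m$. Thus $\gamma$ is a $\C((t))$-point of an abelian variety that is defined and semistable over $\C((t^m))$.

The component group of its N\'eron model over $\C[[t]]$ is the cokernel of the monodromy pairing \cite[IX.11.5]{SGA7}, so $t\mapsto\zeta t$ acts trivially on it. The class of $\gamma$ in that group is therefore killed by the automorphism $1-[\zeta]$, and is zero. Hence $x\in\tilde G$, where only the zero section is fixed. This proves the claim.

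By \cite[Theorem 2.6]{Kol}, the sheaf $R^if_*\co_P$ is the zeroth Hodge graded piece of the canonical extension of $R^if_*\C|_X$. The monodromy is unipotent, so this is $\bigwedge^i\Lie\tilde G'$. The coherent Lefschetz formula \cite{BFQ} now reads
\[
\ch_\zeta(\Lambda_{-1}\Lie\tilde G')=\ch_\zeta(\Lambda_{-1}\omega_{\tilde G})^{-1}.
\]
For $a\in(\Z/m)^\times$, the $\zeta^a$-eigenbundle in the de Rham bundle of $\tilde G$ is $\cV$ if $\eps(a)=-1$, and is $\cV^\vee$ otherwise. In terms of the Chern roots $t_j$ of $\cV$, we have shown that
\[
\prod_{a,j}\big(1-\zeta^ae^{-\eps(a)t_j}\big)=1 .
\]
The degree $k$ part of the logarithm is $\pm\sum_a\eps(a)^k\operatorname{Li}_{1-k}(\zeta^a)\cdot\ch_k(\cV)$. By the partial fraction expansion of the cotangent, the coefficient is a nonzero multiple of $\sum_{(j,m)=1}\eps(j)^kj^{-k}$, which is not zero.
\end{proof}

\section{Hecke operators}\label{s:hecke}

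In this section $X=X_L$, with $r,s\ge2$. Choose a model for which $S$ is obtained from the Baily--Borel compactification by blowing up in the boundary. The class $\lambda$ is pulled back from an ample class on that compactification. So there is an effective $\Q$-divisor $\Sigma$, supported on $S\smallsetminus X$, such that $\mathsf a=\lambda-\Sigma$ is ample.

An element $g\in\SU(W)(\Q)$ defines a Hecke correspondence. It extends to maps $\pi_1,\pi_2:\cS_g\to\cS$ from a model, and we put $T_g=\deg(\pi_1)^{-1}\pi_{1*}\pi_2^*$. The two pullbacks of $A$ are isogenous, so $\pi_1^*\lambda=\pi_2^*\lambda$ on $S_g$.

For any prime $q$, strong approximation provides a sequence of elements $g\in\SU(L[1/q])$ with $\deg\pi_1\to\infty$. For such $g$, the two pullbacks of $E\subset\cV$ are isomorphic over $\cS_g[1/q]$, compatibly with the metrics.

\begin{proposition}\label{prop:hecke}
Let $\gamma\in H^i(S(\C),\C)$ with $i\le2n-3$. As $\deg\pi_1\to\infty$, the classes $T_g\gamma$ converge to a polynomial in the Chern classes of $E$. In particular, the limit is zero if $i$ is odd.
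\end{proposition}

\begin{proof}
Let $\Omega$ be the Chern form of $\lambda$, and let $\varpi$ be a K\"ahler form in the class $\mathsf a$. The invariant forms on the symmetric domain are the polynomials in the Chern forms of $E$. By \cite{Mu} they are integrable on $S$ and represent the corresponding classes.

Suppose that $\varpi_1,\varpi_2$ are positive $(1,1)$-forms. Let $\gamma$ be an $(a,b)$-form bounded with respect to $\varpi_2$, and let $\eta$ be a form of complementary type bounded with respect to $\varpi_1$. Simultaneous diagonalization gives
\begin{equation}\label{eq:CS}
|\gamma\wedge\eta|\ll(\varpi_2^a\varpi_1^{d-a})^{1/2}(\varpi_2^b\varpi_1^{d-b})^{1/2}.
\end{equation}
Taking $(\varpi_1,\varpi_2)=(\Omega,\varpi)$, we see that a smooth form $\gamma$ on $S$ is integrable when viewed as a vector-valued function on $\Gamma_L\backslash\SU(W)(\R)$. Its mean $\gamma^\natural$ is an invariant form.

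We first show that
\begin{equation}\label{eq:mean}
(\varpi^j)^\natural=\Omega^j\qquad\text{for }j\le n-2 .
\end{equation}
It suffices to prove that $(\lambda^j-\mathsf a^j)\Theta=0$ for every Schur class $\Theta$ of $E$ of degree $d-j$. The bundle $E$ is nef, by Fujita--Kawamata semipositivity. The Fulton--Lazarsfeld inequalities for nef bundles \cite{DPS} therefore give
\[
(\lambda^j-\mathsf a^j)\Theta=\sum_l\Sigma\,\lambda^l\mathsf a^{j-1-l}\,\Theta\ge0 .
\]
Now $\lambda^{d-j}=(2\xi)^{d-j}$ is a combination of all the $\Theta$ with positive coefficients. Also $\Sigma\lambda^{d-j}=0$, because the Baily--Borel boundary has dimension $d-n+1<d-j$. This proves \eqref{eq:mean}.

Let $0\le\phi\le1$ be continuous with compact support in $X(\C)$. Hecke points for congruence subgroups of $\SU(W)$ equidistribute as the degree tends to infinity \cite[Theorems 1.6 and 1.7]{COU}. So $T_g(\phi\gamma)\to(\phi\gamma)^\natural$ pointwise, and boundedly in the invariant norm. For $\gamma$ and $\eta$ smooth on $S$, it follows that
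\begin{equation}\label{eq:interior}
\int T_g(\phi\gamma)\wedge\eta\longrightarrow\int(\phi\gamma)^\natural\wedge\eta .
\end{equation}

To control what is left, put $I_g(j)=\int T_g((1-\phi)\varpi^j)\wedge\varpi^{d-j}$. Since $\mathsf a$ and $\lambda$ are nef and $\Sigma$ is effective,
\[
\pi_2^*\mathsf a^j\cdot\pi_1^*\mathsf a^{d-j}\le\pi_2^*\lambda^j\cdot\pi_1^*\mathsf a^{d-j}=\deg(\pi_1)\,\lambda^j\mathsf a^{d-j}.
\]
Thus every $I_g(j)$ is bounded, uniformly in $g$ and $\phi$. For $j\le n-2$, this inequality together with \eqref{eq:mean} and \eqref{eq:interior} gives
\[
\limsup_g I_g(j)\le\int\big((1-\phi)\varpi^j\big)^\natural\wedge\varpi^{d-j},
\]
and the right side tends to $0$ as $\phi$ increases to $1$.

Finally, let $\gamma$ be closed of type $(a,b)$ with $a+b=i$, so that $\min(a,b)\le n-2$. By \eqref{eq:CS} on $S_g$,
\[
\int T_g((1-\phi)\gamma)\wedge\eta\ll\big(I_g(a)I_g(b)\big)^{1/2}.
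\]
Hence $\int T_g\gamma\wedge\eta\to\int\gamma^\natural\wedge\eta$ for every closed $\eta$, as required.
\end{proof}

\section{Heights of cycles}\label{s:heights}

Let $\cS$ be a model of any family, and put $\widehat p_k=\widehat p_k(E)+\widehat p_k(Q)$. We determine this class numerically, up to one constant.

\subsection{The height functional}

By definition, $\widehat p_k$ is the sum of the corresponding class for smooth metrics and a log-log Bott--Chern form $\beta$. By \eqref{eq:flat} the form $dd^c\beta$ is smooth. Log-log forms compute the same Deligne cohomology as smooth forms \cite[\S\S2--3]{BKK}. So $\beta$ is congruent modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$ to a smooth form, which is unique modulo the images of smooth forms.

Thus $\widehat p_k$ is represented by smooth data with zero curvature. Let $h_k(z)$ be the normalized height, for these data, of the closure of a $(k-1)$-cycle $z$ on $S$. Vertical cycles have height zero by Proposition \ref{prop:special}. It follows that $h_k$ is a linear map $\CH_{k-1}(S)\to\R$, and that
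\begin{equation}\label{eq:h}
\widehat\deg(\widehat p_k\cdot\widehat\alpha)=h_k(\alpha)
\end{equation}
for every polynomial $\widehat\alpha$ of complementary degree in the arithmetic Chern classes. For a morphism $f$ of models, the functional of the pulled-back family is $h_k\circ f_*$.

\begin{proposition}\label{prop:hom}
Let $\cS$ be as in \S\ref{s:hecke}, with $r,s>k$. Then $h_k$ vanishes on homologically trivial cycles.
\end{proposition}

\begin{proof}
Fix a prime $v$ of $F$ above $p$, and a prime $\ell\neq p$. Let $R$ be the local ring at $v$, let $R^h$ be its henselization, and let $K$ be the fraction field of $R^h$. We use continuous \'etale cohomology with coefficients in $\Q_\ell(k)$.

By Proposition \ref{prop:generic}, the class $p_k(\cV)\in H^{2k}(\cS_R)$ lifts to some
\[
c_v\in H^{2k}_{\cS_v}(\cS_R)=H^{2k}_{\cS_v}(\cS_{R^h}).
\]
By Proposition \ref{prop:special} this lift dies in $H^{2k}(\cS_{R^h})=H^{2k}(\cS_v)$. So it is the boundary of a class $\upsilon\in H^{2k-1}(\cS_K)$, which is determined up to the images of $H^{2k-1}(\cS_F)$ and $H^{2k-1}(\cS_{R^h})$. Both groups map to zero in the geometric cohomology $H^{2k-1}(S)$: the first by purity, and the second by Lemma \ref{lem:wt}.

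The image $\bar\upsilon\in H^{2k-1}(S)$ is therefore an invariant of the bundle $\cV$ on $\cS_R$, and is compatible with pullback. For $g\in\SU(L[1/q])$ with $q\ne p$ we get $\pi_1^*\bar\upsilon=\pi_2^*\bar\upsilon$, so $T_g\bar\upsilon=\bar\upsilon$. By Proposition \ref{prop:hecke} we can choose $g$ so that $1$ is not an eigenvalue of $T_g$ in degree $2k-1$. Hence $\bar\upsilon=0$.

This vanishing persists on an alteration, and it suffices to prove the proposition there. So we now assume that $\cS$ is regular and projective. By Proposition \ref{prop:generic},
\[
\widehat p_k=\Big(\sum_vV_v,\ \beta_0\Big),
\]
where the $V_v$ are vertical cycles and $\beta_0$ is a harmonic form. Let $z$ be homologically trivial. After summing its conjugates we may assume that it is defined over $F$. The form $\beta_0$ contributes nothing to $h_k(z)$.

Take $c_v$ to be the class of $V_v$. Up to sign, the intersection number of $V_v$ with the closure of $z$ is the valuation of $\operatorname{tr}_z(\upsilon)\in H^1(K,\Q_\ell(1))$; this is the usual cohomological description of local intersection numbers \cite[\S2]{Be}. Since $\bar\upsilon=0$, the class $\upsilon$ has an image in $H^1(K,H^{2k-2}(S))$. The trace is obtained by pairing this image with the homology class of $z$, and so is zero.
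\end{proof}

\subsection{Independence of the family}

\begin{theorem}\label{thm:kappa}
For each $k\ge2$ there is a constant $\kappa_k\in\R$, depending only on $k$ and $\kk$, such that for every model of every family,
\[
h_k(z)=k\,\kappa_k\int_zp_{k-1}(E).
\]
Moreover, $h_1(z)=\kappa_1\deg z$ for a constant $\kappa_1$ depending on the family.
\end{theorem}

\begin{proof}
Multiplying $A$ by a constant CM elliptic curve does not change $h_k$ for $k\ge2$, and changes $h_1$ by a multiple of the degree. By functoriality it therefore suffices to treat the models in Proposition \ref{prop:hom}. That proposition settles $k=1$.

In general it gives $h_k(z)=\int_z\gamma$ for some $\gamma\in H^{2k-2}(S(\C),\R)$. It also shows that the image of $h_k$ has finite dimension over $\Q$. Choose a prime $q$ such that $\log q$ is not in this image. For $g\in\SU(L[1/q])$ and a cycle $z'$ on $S_g$ we have
\[
h_k(\pi_{1*}z')-h_k(\pi_{2*}z')\in\Q\log q ,
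\]
so the difference is zero. Taking $z'=\pi_1^*z$ gives $h_k(z)=\int_zT_g\gamma$. By Proposition \ref{prop:hecke},
\[
h_k(z)=\int_z\gamma_L(E)
\]
for a polynomial $\gamma_L$ of weighted degree $k-1$ in the power sums.

Take two lattices $L_1,L_2$, each with both entries of its signature larger than $k$. The class $\widehat p_k$ is additive in products of abelian schemes. Pulling back along $X_{L_1}\times X_{L_2}\to X_{L_1\oplus L_2}$, we find that
\[
\gamma_{L_1\oplus L_2}(E_1\oplus E_2)=\gamma_{L_1}(E_1)+\gamma_{L_2}(E_2)
\]
holds numerically. By proportionality and Poincar\'e duality it holds in the cohomology of the product of the compact duals. There the power sums satisfy no relation of degree less than $k$, so this is a polynomial identity. For $k\ge2$ it forces the three polynomials to be equal and additive. They are therefore one and the same multiple of $p_{k-1}$.
\end{proof}

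\section{The ramified primes}\label{s:ramified}

The inclusion $E\oplus E^c\subset\omega$ need not be an equality at primes dividing $D$. We now compute the effect on the volume. Recall that $r\ge s\ge1$ and that $D$ is odd.

\subsection{Statement of the result}

Fix $p\mid D$. Let $K$ be the completed maximal unramified extension of $\kk_p$, with ring of integers $O$ and residue field $\F$. Put $\pi=\sqrt{-D}$ and $\mathsf q=u^2-\pi^2$, so that $\co_\kk\otimes O=O[u]/(\mathsf q)$. Cohomology has coefficients in $\Q_\ell$ with $\ell\ne p$, and we suppress Tate twists.

\begin{definition}
A \emph{datum} on a flat $O$-scheme $Y$ consists of the following.
\begin{enumerate}
\item A locally free $\co_Y[u]/(\mathsf q)$-module $\cH$ of rank $n$, with a perfect hermitian form for the involution $u\mapsto-u$. The coefficient of $u$ in this form is a symplectic form $\langle\cdot,\cdot\rangle$.
\item A $u$-stable Lagrangian subbundle $\omega\subset\cH$. Its eigenspaces on $Y_K$ for $u=-\pi$ and $u=\pi$ must extend to subbundles $E$ and $E^c$ of ranks $s$ and $r$.
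\end{enumerate}
\end{definition}

Put $E'=\omega/E^c$, and let $\Delta$ be the vertical divisor of $\det E\to\det E'$. Write $[\pi]$ for the divisor of $\pi$. If $Y$ is proper of relative dimension $d$, put
\[
z=\lambda^{d+1}-(\lambda-\Delta)^{d+1}\in H^{2d+2}_{Y_\F}(Y),\qquad\rho(Y)=\frac{\int_Yz}{\int_Y[\pi]\lambda^d}.
\]
The denominator will always be nonzero. Let $w_\ev$ be the sum of the $w_k$ with $k$ even.

\begin{theorem}\label{thm:local}
Let $\cS$ be a model of $X_L$, with $L\subset W$ self-dual. Then
\[
\rho(\cS\otimes_{\co_\kk}O)=2w_\ev+\begin{cases}\dfrac{s(d+1)}n\cdot\dfrac{1-y_p}{1+y_p}&\text{if $n$ is even,}\\[1.5ex]0&\text{if $n$ is odd.}\end{cases}
\]
\end{theorem}

We will show that the left side is a weighted average of the values of $\rho$ for two data on a local model, and then compute those two values.

\subsection{The local model}

Let $b$ be the standard symmetric form on $O^n$, and extend it to a hermitian form $h$ on $\Lambda=O[u]^n$. Let $T$ be the tautological bundle on $\Gr=\Gr_s(O^n)$. Over the generic fiber, the graph of $\pi^{-1}b:T\to T^\vee$ is a Lagrangian in $T\oplus T^\vee$. Let $M$ be the closure of this section in the Lagrangian Grassmann bundle, and let $\Gamma$ be the tautological Lagrangian on $M$. This is a modification of the local model of Pappas \cite{Pa}; for $s=1$ compare Kr\"amer \cite{Kr}.

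Write the elements of $\cH=\Lambda/\mathsf q\Lambda$ as $v-\frac12(u+\pi)a$ with $v,a\in O^n$. The conditions $v\in T$ and $(v,b(a,\cdot)|_T)\in\Gamma$ define a subbundle $\omega$, and hence a datum on $M$. For this datum
\begin{equation}\label{eq:graph}
E\cong T,\qquad E'\cong\Gamma,\qquad E\to E'\ \text{ is }\ a\mapsto(\pi a,b(a,\cdot)).
\end{equation}
Moreover, $E^c\cong(\co_M^n/T)^\vee$. By flatness, every datum with a trivialization of $\cH$ is pulled back from $M$ in a unique way.

Since $p$ is odd, every $\cH$ is \'etale locally trivial, and the unitary group of $\Lambda/\mathsf q\Lambda$ is smooth. Let $\cG$ be its fiberwise identity component. It contains $\SO_n$, which is a Levi subgroup of $\cG_\F$. A datum on a proper $Y$ gives a map $Y\to[M/\cG]$ after an \'etale double cover. Such a cover does not change $\rho$, and we make it without comment.

The map $[M/\SO_n]\to[M/\cG]$ is smooth, and over $\F$ its fibers are affine spaces. So it induces isomorphisms on the cohomology of the special fibers, and on cohomology supported there.

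Let $\Lambda'\subset\Lambda\otimes\co_M$ be the preimage of $\omega$. It is locally free over $\co_M[u]$, and $\mathsf q^{-1}h$ is perfect on it. Let $M'$ denote the scheme $M$ with the second datum
\[
\mathsf q\Lambda/\mathsf q\Lambda'\subset\Lambda'/\mathsf q\Lambda',
\]
in which we change the action of $u$ by a sign. Passing from $M$ to $M'$ has the effect
\begin{equation}\label{eq:swap}
(\omega,E,E',\lambda,\Delta)\longmapsto(\omega^\vee,E'^\vee,E^\vee,-\lambda,\Delta).
\end{equation}
The orthogonal bundles $\bar\Lambda=\Lambda/u\Lambda$ and $\bar\Lambda'=\Lambda'/u\Lambda'$ are $\SO_n$-equivariant. They have the same class in equivariant $K$-theory, because their difference is the class of the cone of $u$ on $\cH/\omega$.

\subsection{Two Euler classes}

Let $n$ be even. An \emph{orientation} of an orthogonal bundle is a choice of one of its two families of maximal isotropic subspaces. It determines an Euler class \cite{EG}, whose square is $(-1)^{n/2}c_n$.

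Fix an orientation of $\bar\Lambda$. On $M_K$ the identity is a similitude $\bar\Lambda\to\bar\Lambda'$, and we use it to orient $\bar\Lambda'$. This orientation extends over $M$, because
\begin{equation}\label{eq:det}
\det\Lambda'=(u+\pi)^r(u-\pi)^s\det\Lambda .
\end{equation}
Let $e,e'\in H^n([M/\SO_n])$ be the Euler classes of $\bar\Lambda,\bar\Lambda'$. Then $e'^2=e^2$, and $e'=e$ on the generic fiber. Both classes can be pulled back along any map to $[M_\F/\cG]$.

\begin{lemma}\label{lem:strata}
We have $e'=\pm e$ equivariantly on each connected component of the locus in $M_\F$ where $u|_\omega$ has rank $j$. At a point with $j=0$, the similitude $u:\bar\Lambda\to\bar\Lambda'$ respects orientations exactly when $s$ is even.
\end{lemma}

\begin{proof}
Let $U\subset\bar\Lambda$ and $U'\subset\bar\Lambda'$ be the images of $\Lambda'$ and $u^2\Lambda$. They are isotropic of rank $j$, and $U'\cong U^\vee$. Both $U^\perp/U$ and $U'^\perp/U'$ are similar to $\ker(u|_\omega)/u\omega$. The first claim follows from $e=\pm c_j(U)\,e(U^\perp/U)$ and its analogue for $e'$.

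Whether a similitude with multiplier $\mu$ respects orientations is detected by the sign $\det/\mu^{n/2}$, computed with the generators in \eqref{eq:det}. For the identity on $M_K$ we have $\det=(-1)^s\pi^{-n}$ and $\mu=-\pi^{-2}$. For $u$ we have $\det=1$ and $\mu=-1$. The two signs differ by $(-1)^s$.
\end{proof}

We need a description of $e'$ that can be used on the Shimura variety. Let $Z$ be a reduced scheme mapping to $[M_\F/\cG]$. A \emph{partner} of $(\cH,\omega)$ is a second locally free $\co_Z[u]/(u^2)$-module $\cH'$ of rank $n$ with a perfect hermitian form, together with a $u$-linear surjection $\varphi:\cH'\to\omega$ with Lagrangian kernel. We require a constant $c\in\F^\times$ such that, at every geometric point,
\begin{equation}\label{eq:partner}
\varphi(x)=ux_1,\ \varphi(y)=uy_1\quad\Longrightarrow\quad\langle ux,y\rangle=c\,\langle ux_1,y_1\rangle .
\end{equation}

\begin{lemma}\label{lem:partner}
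For any partner, $\cH'/u\cH'$ has an orientation, compatible with base change, whose Euler class is $e'$. At a point where $\omega=u\cH$, the similitude $u^{-1}\varphi:\cH'/u\cH'\to\cH/u\cH$ respects orientations exactly when $s$ is even.
\end{lemma}

\begin{proof}
After passing to an affine space fibration over $Z$, we may assume that $Z$ maps to $[M_\F/\SO_n]$. Then $\cH'_0=\Lambda'/u^2\Lambda'$ is a partner, and the claims hold for it by Lemma \ref{lem:strata}. It suffices to join any other partner $\cH_1'$ to it by a family over $\mathbb A^1$.

Rescale both forms so that $c=1$. Equip $\cH_0'\times_\omega\cH_1'$ with the form $(1-t)\langle\cdot,\cdot\rangle_0+t\langle\cdot,\cdot\rangle_1$, and divide by its radical. The quotient $\cH'_t$ is a symplectic extension of $\omega$ by $\omega^\vee$. It carries an action of $u$ and satisfies \eqref{eq:partner}.

It remains to check that $\cH'_t$ is locally free over $\co[u]/(u^2)$. This means that the symmetric form $\langle ux,y\rangle$ has rank $n$ at each point. Let $j$ be the rank of $u|_\omega$. The subspace $N=\varphi^{-1}(\ker u)$ has codimension $j$, and by \eqref{eq:partner} the form has rank $n-2j$ on $N$. The subspace $\ker\varphi$ is orthogonal to $N$, and pairs with $\cH_t'/N$ with rank $j$. So the total rank is $n$.

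The same construction with three partners shows that the resulting orientation is independent of choices.
\end{proof}

The datum $M'$ has the constant partner $\mathsf q\Lambda/\mathsf q^2\Lambda$. So its class $e'$ is zero.

\begin{proposition}\label{prop:frob}
On the special fiber of $\cS\otimes_{\co_\kk}O$ we have $e'=y_pe$.
\end{proposition}

\begin{proof}
On the normalization of the reduced special fiber, the map $\Psi$ of \eqref{eq:FV} makes $\cH$ a partner of $(\cH^{(p)},\omega^{(p)})$. Only \eqref{eq:partner} needs proof. It is an identity between two forms on $\ker u/\operatorname{im}u$, computed on $\omega^{(p)}$. This space involves only the abelian piece in \eqref{eq:pieces}, because the toric pieces are free over $\F[u]/(u^2)$. In the Dieudonn\'e module of $B$ we have $\langle Vx,Vy\rangle=p\langle x,y\rangle^{\sigma^{-1}}$ and $u^2=-D$. This gives \eqref{eq:partner} with $c=D/p$.

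Frobenius pullback multiplies Euler classes by $p^{n/2}$. Lemma \ref{lem:partner} therefore gives $e=\pm p^{n/2}e'$ on the normalization. The sign compares two orientations of $\cH/u\cH$. It is defined pointwise and is constant on each irreducible component. By Zariski's connectedness theorem it is constant on each geometric fiber of $\cS$. By Lemma \ref{lem:wt}, the relation holds on the special fiber itself.

We compute the sign at the reduction $A_1\times\dots\times A_n$ of the point in Lemma \ref{lem:product}. There $\omega=u\cH$. The $A_i$ are supersingular, so by Skolem--Noether there are $\co_\kk$-linear quasi-isogenies $A_1\to A_i$. Multiplying by suitable elements of $\kk^\times$ makes them isogenies of degrees $m_i$ prime to $p$.

They identify $\cH/u\cH$, with its operator $u^{-1}\Psi$, with the tensor product of the corresponding line for $A_1$ and the quadratic space $\langle m_1,\dots,m_n\rangle$ over $\F_p$. So $u^{-1}\Psi$ preserves the two families exactly when that space is split, that is, when $(-1)^{n/2}\prod m_i$ is a square modulo $p$.

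Comparing Tate modules shows that $\prod m_i$ and $\det W$ agree modulo local norms at every finite prime other than $p$. At infinity they differ by $(-1)^s$. The product formula gives $\big(\frac{\prod m_i}{p}\big)=(-1)^s\inv_p(W)$. The factor $(-1)^s$ cancels against the one in Lemma \ref{lem:partner}, so the sign is $(\frac{-1}p)^{n/2}\inv_p(W)$.
\end{proof}

\subsection{Reduction to the local model}

\begin{proposition}\label{prop:reduce}
Let $Y$ be proper of relative dimension $d$, with a datum such that the Chern classes of $\cH/u\cH$ vanish on $Y_\F$.
\begin{enumerate}
\item If $n$ is odd, then integration over $Y$ is a multiple of integration over $M$, as functionals on $H^{2d+2}_{M_\F}([M/\cG])$.
\item If $n$ is even and $e'=ye$ on $Y_\F$ with $y\neq\pm1$, then
\[
\rho(Y)=\frac{\rho(M')+y\,\rho(M)}{1+y}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The Chern classes of the $(-\pi)$-eigenbundle of $\cH$ define a complex
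\[
\cC=\bigotimes_{0<2i<n}\operatorname{Cone}\big(c_{2i}:\Q_\ell[-4i]\to\Q_\ell\big)
\]
on $B\cG$. Put
\[
N^*=H^*_{M_\F}([M/\cG],\cC)=H^*_{M_\F}([M/\SO_n],\cC).
\]
The classes $c_{2i}$ vanish in $H^*(Y)=H^*(Y_\F)$, so $\Q_\ell\to\cC$ has a retraction on $Y$. Hence integration over $Y$ extends to a functional on $N^{2d+2}$. In case (2) this functional kills $(e'-ye)N^{2d+2-n}$.

Let $\tau:\operatorname{Spec}O\to B\SO_n$ be the universal torsor. The ring $H^*(B\SO_n)$ is a polynomial ring on these $c_{2i}$, together with $e$ if $n$ is even. By Borel's transgression theorem, $R\tau_*\Q_\ell$ is isomorphic to $\cC$ for odd $n$, and to $\cC\otimes\operatorname{Cone}(e)$ for even $n$.

For odd $n$ it follows that
\[
N^{2d+2}=H^{2d+2}_{M_\F}(M)=H^{2d+1}(M_K).
\]
This is a line, since $M_K$ is a Grassmannian. This proves (1).

For even $n$ put $\cC_y=\cC\otimes\operatorname{Cone}(e'-ye)$. The quotient $N^{2d+2}/(e'-ye)N^{2d+2-n}$ injects into the middle term of the exact sequence
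\[
H^{2d+1}([M_K/\SO_n],\cC_y)\to H^{2d+2}_{M_\F}([M/\SO_n],\cC_y)\to H^{2d+2}([M_\F/\SO_n],\cC_y),
\]
whose last term is identified by proper base change. On $M_K$, and on each stratum in Lemma \ref{lem:strata}, the class $e'-ye$ is a nonzero multiple of $e$. So there $\cC_y$ is isomorphic to $R\tau_*\Q_\ell$. The first term is therefore $H^{2d+1}(M_K)$. The last term vanishes, because the strata have no compactly supported cohomology above degree $2d$. Thus the quotient has dimension at most one.

We now exhibit a functional on it. Equivariant integration over $M$ maps $N^{2d+2+*}$ to $H^*(B\SO_n,\cC)=\Q_\ell[e]$. For $x\in N^{2d+2}$ put
\[
\psi(x)=\int_Mx,\qquad\psi'(x)=e^{-1}\int_Me'x .
\]
For $x\in N^{2d+2-n}$ we have $\int_Mx=0$ for reasons of degree. Since $e'^2=e^2$, this gives
\[
\psi(ex)=\psi'(e'x)=0,\qquad\psi'(ex)=\psi(e'x).
\]
Hence $\psi'+y\psi$ kills the multiples of $e'-ye$. Also $\psi'([\pi]\lambda^d)=\psi([\pi]\lambda^d)\neq0$, because both can be computed on the generic fiber, where $e'=e$.

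So integration over $Y$ is proportional to $\psi'+y\psi$. The case $Y=M'$ and $y=0$ shows that $\psi'(z)/\psi'([\pi]\lambda^d)=\rho(M')$, and (2) follows.
\end{proof}

\subsection{Two intersection numbers}

Let $F_1\to F_2$ be a map of rank $s$ bundles on $Y$ that is an isomorphism on $Y_K$. Glue two copies of $Y$ along $Y_K$, and glue $F_1$ to $F_2$. For a characteristic class $P$, the glued bundle defines a lift $\delta P\in H^*_{Y_\F}(Y)$ of $P(F_2)-P(F_1)$. We use the following properties.
\begin{itemize}
\item $\delta$ is additive in compositions and obeys the Leibniz rule.
\item $\delta\ch$ is the localized Chern character of $[F_1\to F_2]$.
\item For multiplication by $\pi$, we have $\delta p_k=kp_{k-1}[\pi]$ and $\delta c_s=c_{s-1}[\pi]$.
\item For any section of $F_1$, the class $\delta c_s$ is supported on the locus in $Y_\F$ where its image in $F_2$ vanishes. Indeed, elsewhere the glued bundle has a nowhere vanishing section.
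\end{itemize}

\begin{lemma}\label{lem:sum}
We have $\rho(M)+\rho(M')=4w_\ev$.
\end{lemma}

\begin{proof}
On $M$ we have $\lambda-\Delta=2c_1(E)$ and $\lambda+\Delta=2c_1(E')$. By \eqref{eq:swap},
\[
\rho(M)+\rho(M')=2\int_M\delta(\xi^{d+1})\Big/\int_{\Gr}\xi^d ,
\]
where $\delta$ refers to $E\to E'$.

Apply \eqref{eq:alpha} to the pairs $(E,(E^c)^\vee)$ and $(E',(\omega/E)^\vee)$. The total power sums of the first pair vanish. The complexes $[E\to E']$ and $[E^c\to\omega/E]$ are quasi-isomorphic. The Leibniz rule therefore gives
\[
\delta(\xi^{d+1})=\sum_k\big(1+(-1)^k\big)\,\delta p_k(E\to E')\cdot\alpha_k ,
\]
with $\alpha_k$ evaluated on the second pair.

Since $\Gamma$ is Lagrangian, $[\Gamma\to T]$ is quasi-isomorphic to $[T^\vee\to\Gamma^\vee]$. So $\delta p_k(E'\to T)=0$ for even $k$. The composition $E\to E'\to T$ is multiplication by $\pi$, by \eqref{eq:graph}. Hence $\delta p_k(E\to E')=kp_{k-1}(E)[\pi]$ for even $k$. Now use Lemma \ref{lem:weights}.
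\end{proof}

\begin{lemma}\label{lem:diff}
If $n$ is even, then $\rho(M')-\rho(M)=2s(d+1)/n$.
\end{lemma}

\begin{proof}
Let $M^+\to\Gr^+$ be the local model of signature $(r+1,s)$, which has relative dimension $d+s$. Both Grassmannians are smooth over the stack of rank $s$ bundles with a symmetric form, and $M$ and $M^+$ are pulled back from the same modification of that stack. So $M\subset M^+$ is the zero scheme of a regular section of $T^\vee$, namely the last coordinate.

We keep the notation $z=\lambda^{d+1}-(\lambda-\Delta)^{d+1}$ on $M^+$, and put $J=\int_{\Gr^+}c_s(T)(2\xi)^d$. Then $\rho(M)=J^{-1}\int_{M^+}c_s(E)z$.

By \eqref{eq:swap}, $\rho(M')$ is the ratio of the integrals of $c_s(E')z$ and $[\pi]c_s(E')\lambda^d$ for the second datum on $M^+$. As $n+1$ is odd, Proposition \ref{prop:reduce}(1) lets us compute this ratio with the first datum instead. Hence
\begin{equation}\label{eq:diff}
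\rho(M')-\rho(M)=J^{-1}\int_{M^+}\delta c_s(E\to E')\cdot\big(\lambda^{d+1}-(2\xi)^{d+1}\big).
\end{equation}

We claim that $\int\delta c_s(E\to E')\,\xi^{d+1}=0$. Twist the map by $\co(m)$ with $m\gg0$, and take a section $\sigma$ of $T(m)$ whose reduction is general. By \eqref{eq:graph}, the twisted class is supported over the locus in $\Gr^+_\F$ where $\sigma\in\ker b|_T$. The stratum where $b|_T$ has corank $j$ has codimension $j(j+1)/2$, and on it this condition has codimension $s-j$. So the locus has dimension at most $d$, and $\xi^{d+1}$ vanishes on it. The twisted integral is a polynomial in $m$, which proves the claim.

We also claim that $\int\delta c_s(E'\to T)\,\lambda^{d+1}=0$. Dualize, and use the last coordinate as a section of $T^\vee$. The class is then supported where the isotropic image $U$ of $\omega$ in $\cH/u\cH=\F^{n+1}$ lies in $\F^n$. Let $j=\dim U\le s$. Such $U$ depend on $j(n-j)-j(j+1)/2$ parameters. Given $U$, the space $\omega/uU^\perp$ is Lagrangian in a space of dimension $2j$. So the possible $\omega$ depend on at most $j(n-j)$ parameters, and $j(n-j)\le d$ because $s\le r$. Since $\lambda$ is pulled back from the Grassmannian parametrizing $\omega$, the claim follows.

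The two claims reduce \eqref{eq:diff} to $J^{-1}\int_{\Gr^+}c_{s-1}(T)(2\xi)^{d+1}$. By Schubert calculus this is $2\chi^{(r+1,r^{s-1})}(1^{d+1})/\chi^{(r^s)}(1^d)$, which is evaluated in Lemma \ref{lem:weights}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
On the special fiber $\cH/u\cH\cong\cV$, so Proposition \ref{prop:special} allows us to apply Proposition \ref{prop:reduce}. For odd $n$ we get $\rho(\cS\otimes O)=\rho(M)=\rho(M')$, and Lemma \ref{lem:sum} finishes the proof. For even $n$, Proposition \ref{prop:frob} gives
\[
\rho(\cS\otimes O)=\frac{\rho(M')+\rho(M)}2+\frac{\rho(M')-\rho(M)}2\cdot\frac{1-y_p}{1+y_p}.
\]
Now use Lemmas \ref{lem:sum} and \ref{lem:diff}.
\end{proof}

\section{The volume calculations}\label{s:volumes}

We first prove both theorems with $\kappa_k$ in place of $\mathbf b_k$, and then identify the constants.

\subsection{The canonical bundle}

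Let $L$ be any lattice, and put $\widehat\xi=\widehat c_1(E)$. By \eqref{eq:alpha}, \eqref{eq:h}, Theorem \ref{thm:kappa} and Lemma \ref{lem:weights},
\[
\frac{\widehat\deg(\widehat\xi^{\,d+1})}{\int_S\xi^d}=\frac{s(d+1)}n\,\kappa_1+\sum_{k=2}^nw_k\kappa_k .
\]
We have $\widehat{\mathcal K}=n\widehat\xi-s\widehat p_1$, and in intersection numbers $\widehat p_1$ may be replaced by $(0,\kappa_1)$. Hence
\begin{equation}\label{eq:K}
\frac{\widehat{\vol}(\widehat{\mathcal K})}{\vol_\C(\widehat{\mathcal K})}=n\sum_{k=2}^nw_k\kappa_k .
\end{equation}

\subsection{The Hodge bundle}

Now let $L$ be self-dual. The pairing identifies $\cH/\cV$ with $\cV^\vee$, and $\cV^c$ maps onto $\sqrt{-D}\cdot\cH/\cV$. So $E^c=\sqrt{-D}\cdot Q^\vee$, and
\begin{equation}\label{eq:Ec}
\widehat c_1(E^c)=-\widehat c_1(Q)-(0,r\log D).
\end{equation}

The Hodge bundle of an elliptic curve with CM by $\co_\kk$ has arithmetic degree $C$. This is the Chowla--Selberg formula, as in \cite[\S5.3]{BH}. Such a curve therefore has $\kappa_1=C$ in signature $(0,1)$. By \eqref{eq:Ec}, it has $\kappa_1=-C-\log D$ in signature $(1,0)$. Evaluating $h_1$ at the point of Lemma \ref{lem:product} gives $\kappa_1=(s-r)C-r\log D$ for $X_L$.

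By \eqref{eq:Ec}, the class $\widehat\lambda_0=\widehat c_1(E)+\widehat c_1(E^c)$ may thus be replaced in intersection numbers by
\[
\frac2n\widehat{\mathcal K}+\Big(0,\ \frac{(r-s)^2}n\,C-\frac{2rs}n\log D\Big).
\]
Using \eqref{eq:K} and the last formula of Lemma \ref{lem:weights}, we find
\[
\frac{\widehat\deg(\widehat\lambda_0^{\,d+1})}{\int_S\lambda^d}=\frac{(d+1)(r-s)^2}n\,C+2\sum_{k=2}^nw_k(\kappa_k-\log D).
\]
Finally $\widehat\omega^{\mathrm{Hdg}}=\widehat\lambda_0+(\Delta,0)$, with $\Delta$ supported above $D$. Passing from $\widehat\lambda_0$ to $\widehat\omega^{\mathrm{Hdg}}$ adds $\rho(\cS\otimes O)\log p$ to this ratio for each $p\mid D$. By Theorem \ref{thm:local}, the result is the formula of Theorem \ref{thm:A} with $\kappa_k$ in place of $\mathbf b_k$.

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

It remains to show that $\kappa_k=\mathbf b_k$ for $k\ge2$. Write $o_k=1$ for odd $k$ and $o_k=0$ for even $k$. In signature $(n-1,1)$, Theorem A of \cite{BH} states that the ratio of the two volumes of the Hodge bundle is
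\begin{equation}\label{eq:BH}
2\sum_{k=1}^n\frac{\mathbf a_k'(0)}{\mathbf a_k(0)}-(1-o_n)\sum_{p\mid D}\frac{2y_p\log p}{1+y_p}-nC_0(n)+\log D .
\end{equation}
Here, with $\pi$ now the usual real number and $\gamma$ Euler's constant,
\begin{align*}
\mathbf a_k(t)&=2^{-k}\pi^{-t-k}D^{k/2}\,\Gamma(t+k)\,L(2t+k,\eps^k),\\
C_0(n)&=2\log(4\pi e^\gamma)-\log D-(n-4)C .
\end{align*}
The functional equation gives
\[
\frac{\mathbf a'_k(0)}{\mathbf a_k(0)}=\mathbf b_k-2o_k\log D+\log(4\pi e^\gamma).
\]
Since $\mathbf b_1=2C+\log D$, the expression \eqref{eq:BH} equals
\[
(n-2)^2C+2\sum_{k=2}^n(\mathbf b_k-o_k\log D)+(1-o_n)\sum_{p\mid D}\frac{1-y_p}{1+y_p}\log p .
\]
For $s=1$, the formula we have just proved is the same expression with $\kappa_k$ in place of $\mathbf b_k$. Hence $\sum_{k=2}^n\kappa_k=\sum_{k=2}^n\mathbf b_k$ for every $n\ge2$, and so $\kappa_k=\mathbf b_k$. This proves Theorem \ref{thm:A}, and Theorem \ref{thm:B} follows from \eqref{eq:K}. \qed

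\begin{remark}
With $\kappa_k=\mathbf b_k$, Theorem \ref{thm:kappa} becomes the numerical form of the identity conjectured in \cite{MR}, for the field $\kk$ and $k\ge2$. It holds for degenerating families, and no prime is inverted.
\end{remark}

\end{document}
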